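\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\def\Q{{\bf Q}}\def\Z{{\bf Z}}\def\A{{\bf A}}\def\N{{\bf N}}
\def\O{{\mathscr O}}\def\F{{\mathscr F}}\def\L{{\mathscr L}}
\def\E{{\mathscr E}}\def\U{{\mathscr U}}
\def\eps{\varepsilon}
\newcommand{\proet}{\operatorname{pro\acute{e}t}}
\newcommand{\eet}{\operatorname{\acute{e}t}}

\begin{document}
\title{On Stein domains and $p$-adic pro-\'etale cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that a $p$-adic analytic space of dimension $n$, \'etale over the affine space or over any smooth Stein space, is Stein if and only if its $p$-adic pro-\'etale cohomology vanishes in degrees $>n$, and that this can be checked locally on the base. We also solve the Levi problem over flag varieties. In particular, every nontrivial connected \'etale covering of the projective space is Stein.
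\end{abstract}
\maketitle

\section*{Introduction}
Let $C$ be the completed algebraic closure of a complete discretely valued field of characteristic $0$ with countable perfect residue field of characteristic $p$, for example $C={\bf C}_p$. Analytic spaces are separated Berkovich spaces. Smooth spaces and \'etale maps have no boundary, i.e., they are partially proper. A space is {\it Stein} if it is a union of affinoids $U_j$, $j\in\N$, each in the interior of the next, with $\O(U_{j+1})$ dense in $\O(U_j)$.

A {\it domain} over a smooth space $S$ is an \'etale map $\pi:X\to S$, with $X$ countable at infinity. It may have infinitely many sheets. It is {\it locally Stein} if every point of $S$ has an open neighbourhood whose inverse image is Stein (or empty). We prove the following converse to Artin vanishing.

\begin{theo}\label{main}
Let $X$ be a domain over a smooth Stein space $S$ of pure dimension $n\geq1$ over $C$. The following conditions are equivalent:

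{\rm (a)} $X$ is Stein.

{\rm (b)} $H^i_{\proet}(X,\Q_p)=0$ for all $i>n$.

{\rm (c)} $X$ is locally Stein over $S$.
\end{theo}

\begin{rema}\label{rem1}
(i) Colmez and Nizio{\l} \cite{CN1} proved that $H^r_{\proet}(\A^n,\Q_p(r))\simeq\Omega^{r-1}(\A^n)/{\rm Ker}\,d$ for $r\geq1$. More generally \cite{CDN,CN2}, if $X$ is smooth and Stein, there is an exact sequence
$$0\to\Omega^{r-1}(X)/{\rm Ker}\,d\to H^r_{\proet}(X,\Q_p(r))\to(H^r_{\rm HK}(X)\widehat\otimes{\rm B}^+_{\rm st})^{N=0,\varphi=p^r}\to0.$$
For $r>n$ both ends vanish (the right one because $H^r_{\rm dR}(X)=0$), which gives (a)$\Rightarrow$(b). Theorem~\ref{main} shows that, among domains over $S$, this description of the cohomology holds {\it only} for Stein spaces, and that its validity is a local question on $S$.

(ii) The implication (b)$\Rightarrow$(a) is special to $p$-adic coefficients. The union of the open bidiscs of radii $(1,|p|)$ and $(|p|,1)$ is not Stein, but its $\ell$-adic ($\ell\neq p$) and de Rham cohomologies are trivial, and its complex analogue is contractible.

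(iii) The implication (c)$\Rightarrow$(a) is the Levi problem. Over the complex numbers it was solved by Oka \cite{Ok} and Docquier--Grauert \cite{DG}; there it fails for singular $S$ \cite{KO}. The closest non-archimedean results in the literature are the global characterizations of Stein spaces by Maculan and Poineau \cite{MP}, which we use. The complex proofs do not carry over: there are no $\bar\partial$-estimates, and the distance to the boundary gives no exhaustion (on the open unit disc it is constant). We use perfectoid covers instead.
\end{rema}

The period maps of $p$-adic Hodge theory take values in flag varieties rather than in Stein spaces. Let $G$ be a simply connected semisimple group over $C$, let $P$ be a parabolic subgroup, and let $\F=G/P$.

\begin{theo}\label{flag}
A domain $X$ over $\F$ is Stein if and only if it is locally Stein and contains no complete curve. If $P$ is maximal, a connected locally Stein domain over $\F$ is either Stein or equal to $\F$.
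\end{theo}

The complex analogue is due to Takeuchi \cite{Ta} for ${\bf P}^n$, and to Hirschowitz \cite{Hi}. An {\it \'etale covering} in the sense of de Jong \cite{dJ} is a map which, locally on the base, is a disjoint union of finite \'etale maps.

\begin{coro}\label{cov}
{\rm (i)} Every connected \'etale covering of a smooth Stein space is Stein.

{\rm (ii)} Every connected \'etale covering of ${\bf P}^n$, or of a Grassmannian, other than the identity, is Stein.
\end{coro}

\begin{rema}
Nontrivial coverings of ${\bf P}^n$ exist. The basic example is the Gross--Hopkins period map, whose source is an open ball (see \cite{dJ}). By the corollary, the cohomology of all of them is given by the sequence in Remark~\ref{rem1}. A conjecture of Hansen and Scholze predicts that local Shimura varieties are Stein (see \cite{Ya} for known cases). We do not prove it here. Our theorems reduce it to the absence of complete curves and to Artin vanishing, locally on $\F$, for the admissible locus.
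\end{rema}

\section{Stein spaces and thick domains}
The special form of $C$ was needed only for (a)$\Rightarrow$(b). From now on, the base field is any complete algebraically closed extension $K$ of $\Q_p$. We call it {\it large} if it is spherically complete with value group ${\bf R}_{>0}$. Any set of such fields embeds in a large one. We write $|f|_Q$ for the sup norm on $Q$, and $\O_b(X)$ for the Banach algebra of bounded functions. The {\it hull} of a compact set $Q\subset X$ is
$$\widehat Q=\{x\in X,\ |f(x)|\leq|f|_Q\text{ for all }f\in\O(X)\}.$$

\smallskip
\noindent{\it Stein spaces}. ---
We use the following facts, for smooth spaces of bounded dimension that are countable at infinity.

(S1) $X$ is Stein if and only if it is holomorphically separable (the $|f|$, $f\in\O(X)$, separate points) and holomorphically convex (all hulls are compact) \cite{MP}.

(S2) Coherent sheaves on a Stein space are acyclic \cite{Ki}, and a Stein space admits a closed immersion into some $\A^m$ \cite{Lu}.

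(S3) Being Stein is stable under products, closed immersions, finite covers, countable disjoint unions, and passage to {\it rational open subsets}, i.e., finite intersections of sets $\{|f|<|g|\}$. In a Stein space, a hull has a basis of Weierstrass neighbourhoods.

(S4) An increasing union of Stein open subsets $X_k$, with $\O(X_{k+1})$ dense in $\O(X_k)$, is Stein. Indeed, by Mittag-Leffler, the functions on the union are dense in each $\O(X_k)$.

\smallskip
\noindent{\it Extension of scalars}. ---
Let $L$ be an extension of $K$, and let $F\in\O(X_L)$. Then $F$ has its coefficients in a subspace of $L$ of countable type. Hence, for any $t<1$, we can write $F=\sum F_k\otimes e_k$, with $F_k\in\O(X)$ and $(e_k)$ a $t$-orthogonal family. If $Q$ is a finite union of affinoids, we have $t\sup|F_k|_Q|e_k|\leq|F|_{Q_L}$, since $K$ is algebraically closed. It follows that:

$\bullet$ $\O(X)\otimes L$ is dense in $\O(X_L)$, and similarly for sections of a line bundle;

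$\bullet$ the hull of $Q_L$ is the inverse image of $\widehat Q$.

\noindent In particular $X$ is Stein if $X_L$ is. Moreover, $X$ is holomorphically separable as soon as $\O(X_L)$ separates $L$-points for every large $L$: two points defining the same seminorm lift to $L$-points defining the same character of $\O(X)$. Finally, if $X$ is not holomorphically convex then, after passing to a large field, some hull contains an {\it escaping sequence}, i.e., a sequence of rational points that leaves every compact set.

\smallskip
\noindent{\it Limits}. ---
Let $K$ be large. Fix a nonprincipal ultrafilter on $\N$; the words ``lim'' and ``most'' refer to it. Let $K'$ be the quotient of $\ell^\infty(K)$ by the sequences with $\lim|\lambda_j|=0$. It is a large extension of $K$.

Let $(F_j)$ be a sequence of functions on a smooth space $X$, bounded on each compact set (where $F_j$ need only be defined for $j\gg0$). If $V$ is an affinoid in the interior of an affinoid $V'$, the map $\O(V')\to\O(V)$ is a uniform limit of maps of finite rank. Hence the class of $(F_j)$ in the ultrapower of the Banach algebra $\O(V)$ lies in the closure of $\O(V)\otimes K'$, which is isometric to $\O(V_{K'})$. This defines
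$$F=\lim F_j\in\O(X_{K'}),\qquad\text{with }|F|_{V_{K'}}=\lim|F_j|_V.$$
The same applies to sections of line bundles. Points $a_j\in V(K)$ define a point $a=\lim a_j\in V(K')$, and $F(a)$ is the class of $(F_j(a_j))$.

\smallskip
\noindent{\it Thick domains}. ---
Let $\Sigma$ be $\A^n$ or $\F$. For small $\eps>0$, let $B_\eps$ be the group of translations of norm $\leq\eps$ in the first case. In the second, let $B_\eps\subset G$ be the exponential of the ball of radius $\eps$ in a Chevalley basis. In both cases $B_\eps$ is a closed polydisc acting on $\Sigma$.

If $X$ is a domain over $\Sigma$, let $X_\eps$ be the set of $x\in X$ such that the orbit map $u\mapsto u\pi(x)$, defined on $B_\eps$ over the residue field of $x$, lifts to a map $u\mapsto ux$ to $X$ sending the origin to $x$. The lift is unique. The definition commutes with extension of scalars, since it says that a certain connected component, with a rational point, of an \'etale space over $B_\eps$ maps isomorphically to $B_\eps$. The next lemma is the analogue of a classical one of Cartan and Thullen.

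\begin{lemm}\label{thick}
{\rm (i)} $X_\eps$ is open and $B_\eps$ acts on it. We have $X_\eps=\bigcup_{\eps'>\eps}X_{\eps'}$ and $X=\bigcup_\eps X_\eps$.

{\rm (ii)} If $X$ is Stein, so is $X_\eps$, and $\O(X)$ is dense in $\O(X_\eps)$.

{\rm (iii)} If $X_\eps$ is Stein for a sequence of $\eps$ tending to $0$, then $X$ is Stein.
\end{lemm}
\begin{proof}
(i) Take $\eps_1>\eps$. The space of $(x,u,y)$ with $\pi(y)=u\pi(x)$ is \'etale and separated over $X\times B_{\eps_1}$. Consider a section over the compact set $\{x\}\times B_\eps$. Along its image the projection is injective, and it is a local isomorphism because the residue extensions are trivial \cite[Th.\,3.4.1]{Be}. So the section extends to a neighbourhood, which contains $V\times B_{\eps'}$ for a neighbourhood $V$ of $x$ and some $\eps'>\eps$. This also works for $\eps=0$. The rest follows from the uniqueness of lifts.

(ii) Let $f:X\to\A^m$ be a closed immersion. Formally, $f(ux)=\sum_\alpha D_\alpha f(x)u^\alpha$, with $D_\alpha f\in\O(X)^m$. For $\eps'>\eps$ and $M>0$, the set
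$$E(\eps',M)=\{x\in X,\ |D_\alpha f(x)|\,{\eps'}^{|\alpha|}\leq M\text{ for all }\alpha\}$$
is compact and equal to its hull. At a point of this set the series converges on $B_\eps$. It defines a map to $\A^m$ which lands in $X$ and lifts the orbit map, since it does so formally. Hence $E(\eps',M)\subset X_\eps$. By (i) and Cauchy's inequalities, every compact subset of $X_\eps$ lies in some $E(\eps',M)$. So $X_\eps$ is exhausted by a sequence of Weierstrass domains of $X$.

(iii) We have $X_\eps=(X_{\eps'})_\eps$ for $\eps'<\eps$. Apply (ii) and (S4).
\end{proof}

\begin{defi}
A domain $Y$ over $\A^n$, with coordinates $z=(z_1,\dots,z_n)$, is {\it thick} if $z$ is bounded on $Y$ and $Y=Y_\eps$ for some $\eps>0$.
\end{defi}

A thick Stein domain is exhausted by $B_\eps$-stable affinoids, namely the sets $E(\eps,M)=\{x,\ |f(ux)|\leq M\text{ on }B_\eps\}$. Only finitely many inequalities are needed to define them, because $\eps^{|\alpha|}|D_\alpha f|\to0$ uniformly on $\{|f|\leq M\}$.

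\section{From pro-\'etale to coherent cohomology}
In this section $X$ is a domain over a smooth Stein space $S\subset\A^m$ of pure dimension $n$, and $z_1,\dots,z_m$ are the coordinates of $\A^m$. The idea is that derivations factor through pro-\'etale cohomology, and that $[\partial,z]=1$.

\begin{prop}\label{der}
Let $j\geq0$. If $H^{n+j}_{\proet}(X,\Q_p)=0$, then $H^j(X,\O)=0$.
\end{prop}
\begin{proof}
Let $\nu:X_{\proet}\to X_{\eet}$ be the projection. By \cite[Prop.\,3.23, Lemma\,3.24]{S2}, we have ${\rm R}^i\nu_*\widehat\O(i)\simeq\Omega^i$, compatibly with products, and the Kummer class of a unit $u$ corresponds to $du/u$. The logarithm sequence
$$0\to\Q_p(1)\to\varprojlim\nolimits_p(1+\widehat\O^{\circ\circ})\to\widehat\O\to0$$
gives a map $\kappa:\widehat\O\to\Q_p(1)[1]$. Locally, a function $f$ can be written $p^{-k}\log u$, so the image of $\kappa(f)$ in $\Omega^1$ is $\pm df$.

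Let $g_1,\dots,g_n\in\O(X)$. Consider the composite
$$\O\xrightarrow{\kappa}{\rm R}\nu_*\Q_p(1)[1]\to{\rm R}\nu_*\Q_p(n)[n]\to{\rm R}\nu_*\widehat\O(n)[n]\to\Omega^n.$$
The second arrow is the cup product with $\kappa(g_2)\cup\cdots\cup\kappa(g_n)$, and the last is the projection to the top cohomology sheaf. The composite is a morphism of sheaves, equal up to sign to
$$D:f\mapsto df\wedge dg_2\wedge\cdots\wedge dg_n.$$
On $H^j$ it factors through $H^{n+j}_{\proet}(X,\Q_p(n))=0$. Hence $Dg_1-g_1D$, which is the multiplication by $dg_1\wedge\cdots\wedge dg_n$, is zero on $H^j(X,\O)$.

The forms $dz_I$, $|I|=n$, generate $\Omega^n_S$. So $1=\sum\theta_I\,dz_I$, where the $\theta_I$ are sections of the dual of $\Omega^n_S$. Thus the identity of $H^j(X,\O)$ is zero.
\end{proof}

The following is the analogue of a theorem of Serre and Laufer (see \cite{La}).

\begin{prop}\label{acy}
If $H^j(X,\O)=0$ for all $j\geq1$, then $X$ is Stein.
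\end{prop}
\begin{proof}
Let $\U$ be a countable family of affinoids whose interiors cover $X$. The augmented \v Cech complex of $\O$ is an exact complex of Fr\'echet spaces. It is therefore strictly exact, and it stays exact after extension of scalars. So we may assume that $K$ is large.

For $a\in S(K)$, let $T(a)$ be the total \v Cech complex of the Koszul complex of $z-a$, the latter being placed in degrees $-m,\dots,0$. The Koszul homology sheaves are supported on the discrete set $\pi^{-1}(a)$. The two spectral sequences give
$$\O(X)/(z-a)\simeq H^0(T(a))\simeq K^{\pi^{-1}(a)}.$$
Hence $X$ is holomorphically separable.

Suppose that a hull $\widehat Q$ contains an escaping sequence $(y_j)$. The points $a_j=\pi(y_j)$ are bounded. Let $c_j\in T(a_j)$ be a cocycle representing the characteristic function of $y_j$. It is a coboundary on the subfamily of those members of $\U$ that do not contain $y_j$, so we can take it to be zero there. Each component of $c_j$ then vanishes for $j\gg0$. Thus $c_j\to0$ in the underlying Fr\'echet space, which does not depend on $j$.

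Null sequences lift along surjections of Fr\'echet spaces, and multiplication by $z-a_j$ preserves them. Subtracting coboundaries of null sequences, we remove successively the components of $c_j$ of \v Cech degree $m,m-1,\dots,1$. We are left with $F_j\in\O(X)$ such that $F_j\to0$ and $F_j(y_j)=1$. This contradicts $y_j\in\widehat Q$.
\end{proof}

\section{Computation of bounded cohomology}
In this section $K$ is large. \v Cech complexes are alternating, with differential $\delta$. Such a complex is {\it $A$-exact} in degree $q$ if every $q$-cocycle $c$ is of the form $\delta b$, with $|b|\leq A|c|$. We take all constants $A$ to be $\geq1$.

\subsection{Thick Stein domains}
The next proposition replaces the $\bar\partial$-estimates.

\begin{prop}\label{bound}
Let $Y=Y_\eps$ be a Stein domain over $\A^n$ on which $|z|\leq R$. Let $(W_i)$ be a finite covering of $Y$ by $B_\eps$-stable rational open subsets. The \v Cech complex of $\O_b$ for this covering is $A$-exact in degrees $\geq1$, with $A$ depending only on $K,n,R,\eps$.
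\end{prop}
\begin{proof}
Rescaling, we may assume that $\eps\leq R<1$. Let $U\subset Y$ be a $B_\eps$-stable affinoid.

\smallskip
{\it A finite chart}. ---
We use a trick of Kedlaya \cite{Ke} and Achinger \cite{Ac}. Choose $h_1,\dots,h_n\in\O(U)$, of norm $\leq1$, lifting a Noether normalization of the reduction of $U$. Let $q$ be a power of $p$ with $|q|<\eps$, and set $t_i=z_i+h_i^q$. The map $t$, from $U$ to the closed unit polydisc, is finite because its reduction is \cite[6.3.5, Th.\,1]{BGR}. It is \'etale because $|\partial h_i/\partial z_k|\leq\eps^{-1}$, so that its Jacobian matrix reduces to the identity.

Put $T_i=1+pt_i$. The map $T$, from $U$ to the unit torus, is a finite \'etale map followed by a rational embedding. So the pullback $\widetilde U$ of the perfectoid torus, with coordinates $T_i^{1/p^\infty}$, is affinoid perfectoid \cite[Th.\,6.3, Th.\,7.9]{S1}. For a rational subset $V\subset U$ we have
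$$\O(\widetilde V)=\widehat\bigoplus\nolimits_{e}\ \O(V)\,T^e,\qquad e\in(\Z[\tfrac1p]\cap[0,1))^n,$$
since this holds for the torus and is preserved by rational localization and by finite \'etale base change. Let $\tau:\O(\widetilde V)\to\O(V)$ be the projection on $e=0$, i.e., Tate's normalized trace. It is continuous and commutes with restrictions.

\smallskip
{\it A uniform bound}. ---
Let $\Delta=\{|T_i-1|\leq|p^2|\eps\}$, a polydisc in the torus. Let $A_0$ be the norm of $\tau$ on $\Delta$, for the sup norms. It is finite, because the sup norm defines the topology of a perfectoid algebra, and it does not depend on $U$. We claim that
\begin{equation}\label{tau}
|\tau f(x)|\leq A_0|f|_{\widetilde V},\quad\text{if }f\in\O(\widetilde V),\ x\in V(K),\ B_\eps x\subset V.
\end{equation}
On $B_{|p|\eps}$ we have $h_i(ux)\equiv h_i(x)$ modulo $p$. Hence $h_i(ux)^q\equiv h_i(x)^q$ modulo $pq$, and $|t(ux)-t(x)-u|<|p|\eps$. So $T$ maps $B_{|p|\eps}x$ isomorphically onto $T(x)\Delta$. Multiplication by $T(x)$ lifts to the perfectoid torus and commutes with $\tau$. This proves (\ref{tau}).

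\smallskip
{\it Passage to the limit}. ---
Let $(U_j)$ be an exhaustion of $Y$ by $B_\eps$-stable affinoids. In the definition of $W_i$, replace each condition $|f|<|g|$ by $|f|\leq(1-\eta_j)|g|$ and $|g|\geq\eta_j$. If $\eta_j\to0$ fast enough, this gives rational coverings $(V_{i,j})_i$ of $U_j$.

Let $c$ be a cocycle of degree $\geq1$. By the almost acyclicity of $\O^+$ \cite[Th.\,6.3]{S1}, we have $c=\delta\tilde b_j$ on $(\widetilde V_{i,j})_i$, with $|\tilde b_j|\leq2|c|$. Set $b_j=\tau\tilde b_j$, so that $\delta b_j=c$. If $Q$ is an affinoid in an intersection $W_I$, the compact set $B_\eps Q$ lies in $V_{I,j}$ for $j\gg0$. Then $|b_j|_Q\leq2A_0|c|$, by (\ref{tau}) and the maximum principle.

Hence $b'=\lim b_j$ is a cochain over $K'$, with $\delta b'=c$ and $|b'|\leq2A_0|c|$. As $K$ is spherically complete, there is a $K$-linear projection $K'\to K$ of norm $1$. Applying it to $b'$ gives the result, with $A=2A_0$.
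\end{proof}

\subsection{Gluing}
We now prove a version of Oka's gluing lemma for bounded functions. The iteration is in the spirit of the theory of Banach coherent sheaves \cite{Le}.

\begin{defi}
A {\it Cousin domain} is a thick domain $Y$ for which there exist $w\in\O_b(Y)$ and $0<\alpha<\beta$ such that $Y^-=\{|w|<\beta\}$ and $Y^+=\{|w|>\alpha\}$ are Stein. We put $Y^0=Y^-\cap Y^+$.
\end{defi}

A thick Stein domain is a Cousin domain, with $w=0$. By Cauchy's inequalities, if $\eps$ is small, $w$ varies by less than $\alpha$ on $B_\eps$-orbits. The sets $\{|w|<\gamma\}$ and $\{|w|>\gamma\}$ are then $B_\eps$-stable for $\gamma\geq\alpha$. In particular $Y^-$, $Y^+$ and $Y^0$ are thick and Stein.

\begin{lemm}\label{MV}
If $Y$ is a Cousin domain, the following sequence is exact:
$$0\to\O_b(Y)\to\O_b(Y^-)\oplus\O_b(Y^+)\to\O_b(Y^0)\to0.$$
\end{lemm}
\begin{proof}
Choose $\alpha<\alpha'<\beta'<\beta$. Let $A$ be as in Proposition~\ref{bound}, and choose $N$ with $A^2(\alpha'/\beta')^N\leq\frac12$. Let $h\in\O_b(Y^0)$, with $|h|\leq1$.

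Cover $Y^-$ by $\{|w|<\alpha'\}$ and $Y^0$. On the overlap, $w^Nh=g'+g$, where $g'$ and $g$ are defined on these two sets and have norm $\leq A{\alpha'}^N$. The functions $g'$ and $w^Nh-g$ glue to $h^-\in\O_b(Y^-)$.

Next, cover $Y^+$ by $\{|w|>\beta'\}$ and $Y^0$. On the overlap, $w^{-N}g=k'+k$, where $k'$ and $k$ are defined on these two sets and have norm $\leq A^2(\alpha'/\beta')^N$. The functions $k'$ and $w^{-N}g-k$ glue to $h^+\in\O_b(Y^+)$. On $Y^0$ we get
$$h=w^{-N}h^-+h^++k,\qquad|k|\leq\tfrac12,$$
with $|h^\pm|$ bounded independently of $h$. By iteration, $\O_b(Y^0)=w^{-N}\O_b(Y^-)+\O_b(Y^+)$. It remains to multiply by $w^N$, which is bounded on $Y$ and invertible in $\O_b(Y^0)$.
\end{proof}

\begin{prop}\label{fib}
Let $Y$ be a Cousin domain and $a\in K^n$. Then $z_n-a_n,\dots,z_1-a_1$ is a regular sequence in $\O_b(Y)$, possibly with zero quotient, and
$$\O_b(Y)/(z-a)\xrightarrow{\ \sim\ }\ell^\infty(\pi^{-1}(a)).$$
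\end{prop}
\begin{proof}
Let $f=z_n-a_n$. The set $Y'=\{f=0\}$ is a Cousin domain over $\A^{n-1}$. By induction on $n$, it suffices to show that $f$, which is injective on $\O_b(Y)$, has cokernel $\O_b(Y')$.

Assume first that $Y=Y_\eps$ is Stein. By Proposition~\ref{bound}, the Mayer--Vietoris sequence of $\O_b$ is exact for the covering by $\{|f|<\eps\}$ and $\{|f|>\eps/2\}$. On the second set and on the overlap, $f$ has a bounded inverse. The translations identify the first set with $Y'\times\{|u|<\eps\}$, on which the cokernel of $f$ is $\O_b(Y')$. We conclude by the snake lemma.

In general, apply this to $Y^-$, $Y^+$ and $Y^0$, and use the snake lemma for the sequence of Lemma~\ref{MV}.
\end{proof}

\subsection{Flag varieties}
Let $\L$ be a very ample line bundle on $\F$. Choose translates $s_0,\dots,s_m$ of its highest weight section with no common zero. Each set $\{s_i\neq0\}$ is a big cell, isomorphic to $\A^n$. We use the metric $\|\sigma\|=|\sigma|/\max_i|s_i|^N$ on $\L^N$. For $r>1$ we put $W_i(r)=\{\|s_i\|>1/r\}$, and we set $W_i=W_i(2)$.

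In this subsection, {\it $Y=Y_\eps$ is a domain over $\F$ which is Stein over each big cell}. We denote by $Y_W$ the inverse image of $W\subset\F$, and by $C^\bullet(N)$ the \v Cech complex of bounded sections of $\L^N$ for the covering $(Y_{W_i})$. An open subset of $\F$ is {\it standard} if it is a finite intersection of sets $W_i(r)\cap\{\alpha<|s_k/s_i|<\beta\}$, with $\alpha\neq0$ and $\beta\leq\infty$.

\begin{lemm}\label{wt}
Given a finite covering of a standard set $W$ by standard sets, the corresponding \v Cech complex of bounded sections of $\L^N$ on $Y_W$ is $A$-exact in degrees $\geq1$, with $A$ independent of $N\geq0$.
\end{lemm}
\begin{proof}
Say $W\subset W_i(r)$, and let $z$ be coordinates on $\{s_i\neq0\}$. A unipotent subgroup of $G$ acts simply transitively on this cell. So $z+u=\gamma(z,u)z$, where $\gamma$ is a morphism to $G$ with $\gamma(z,0)=1$. For $z\in W_i(r)$ and $u$ small enough, $\gamma(z,u)\in B_\eps$. Standard subsets of $W_i(r)$ are stable under small translations. Hence $Y_W$ is a thick Stein domain over the cell, and
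$$Z=\{(y,t)\in Y_W\times\A^1,\ 1/r<|t|<\|s_i(y)\|\}$$
is a thick Stein domain over $\A^{n+1}$. The map $\sigma\mapsto t^N\sigma/s_i^N$ is an isometry from bounded sections to bounded functions on $Z$. Taking the coefficient of $t^N$ gives a left inverse of norm $\leq1$. Both maps commute with restriction to standard subsets, so the lemma follows from Proposition~\ref{bound} for $Z$.
\end{proof}

\begin{prop}\label{serre}
There exist $N_0$ and $A$ such that $C^\bullet(N)$ is $A$-exact in degrees $\geq1$ for all $N\geq N_0$.
\end{prop}
\begin{proof}
We argue by descending induction on the degree $q$; there is nothing to prove for $q>m$. Let $q\geq1$ and assume the result in degrees $>q$.

\smallskip
{\it Step 1. There are $N_1$ and $A_1$ such that, if $N\geq N_1$, every cocycle $c\in C^q(N+1)$ is a sum $\sum s_ic_i$, where the $c_i\in C^q(N)$ are cocycles with $\|c_i\|\leq A_1\|c\|$.}

Let $\partial$ be the differential of the Koszul complex of $(s_0,\dots,s_m)$, whose term of index $l$ is $\Lambda^lK^{m+1}\otimes\L^{N+1-l}$. Over each $W_i$ this complex has a contracting homotopy of norm $\leq2$. We find successively cochains $x_l$, of index $l$ and \v Cech degree $q+l-1$, with $c=\partial x_1$ and $\delta x_l=\partial x_{l+1}$. They vanish for $l>m$. If $x_{l+1}$ is a cocycle and $l\geq1$, then $x_{l+1}=\delta y$ by the induction hypothesis, and we can replace $x_l$ by the cocycle $x_l-\partial y$. Going down in $l$, we make $x_1$ a cocycle. All the bounds are independent of $N$.

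\smallskip
{\it Step 2. For each $r>1$ there is $A(r)$ such that, for all $i$, all $k,N\geq0$, and every cocycle $c\in C^q(N)$, there is a cochain $b'$ with}
$$\|b'\|\leq A(r)^23^k\|c\|,\qquad\|s_i^kc-\delta b'\|\leq\theta:=A(r)^2(3/r)^k\|c\|.$$

By Lemma~\ref{wt}, we have $c=\delta b$ over $W_i(r)$, with $\|b\|\leq A(r)\|c\|$. For each multi-index $I$, choose $l\in I$ and put $w=s_i/s_l$. On $W_I$ we have $\|s_i\|\leq|w|\leq2\|s_i\|$. Cover $W_I$ by $\{|w|<3/r\}$ and $\{|w|>2/r\}$; the second set lies in $W_i(r)$. On the overlap, $\|s_i^kb_I\|\leq(3/r)^k\|b\|$. By Lemma~\ref{wt} again, $s_i^kb_I=e^-+e^+$ there, with $e^-$ and $e^+$ defined over the two sets and of norm $\leq\theta$. Let $b'_I$ be obtained by gluing $e^-$ and $s_i^kb_I-e^+$.

At a point where $\|s_i\|>2/r$, each $b'_I$ is within $\theta$ of $s_i^kb_I$. At any other point, $s_i^kc$ and all the $b'_I$ have norm $\leq\theta$. This proves Step 2.

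\smallskip
{\it Step 3.} Choose $r>3A_1^{m+1}$, and then $k$ with $A(r)^2(3A_1^{m+1}/r)^k\leq\frac12$. Let $c\in C^q(N)$ be a cocycle, with $N\geq N_1+(m+1)k$. By Step 1, $c$ is a sum of monomials of degree $(m+1)k$ in the $s_i$, multiplied by cocycles of norm $\leq A_1^{(m+1)k}\|c\|$. Each monomial is divisible by some $s_i^k$. By Step 2, $\|c-\delta b'\|\leq\frac12\|c\|$ for some $b'$, with $\|b'\|/\|c\|$ bounded independently of $c$ and $N$. We conclude by iteration.
\end{proof}

\begin{coro}\label{fib2}
Let $a\in\F(K)$ and let $N$ be large enough. Then every bounded section of $\L^N$ on $\pi^{-1}(a)$ extends to a bounded section on $Y$. A bounded section on $Y$ that vanishes on $\pi^{-1}(a)$ is a finite sum $\sum\sigma_iG_i$, where $G_i\in H^0(Y,\L^{N-1})$ and $\sigma_i\in H^0(\F,\L)$ vanishes at $a$.
\end{coro}
\begin{proof}
Resolve the skyscraper sheaf at $a$ by finite sums $\E_l$ of powers of $\L$, with $\E_0=\O$ and $\E_1=\L^{-1}\otimes\{\sigma,\ \sigma(a)=0\}$. On a big cell this is a free resolution of $K[z]/(z-a)$, or of $0$. By Proposition~\ref{fib}, the bounded sections of $\E_\bullet\otimes\L^N$ on $Y_{W_I}$ form a resolution of the bounded sections on $\pi^{-1}(a)\cap Y_{W_I}$. So $H^0$ of the total \v Cech complex is the space of bounded sections on $\pi^{-1}(a)$.

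The \v Cech degrees are at most $m$, and for $N\gg0$ Proposition~\ref{serre} applies to $\E_l\otimes\L^N$ for all $l\leq m+2$. So this $H^0$ is also the cokernel of $\E_1\otimes\L^N\to\L^N$ on bounded global sections.
\end{proof}

\section{Proof of Theorem \ref{main} and Theorem \ref{flag}}
\subsection{Escaping sequences}
Let $(\Sigma,\L)$ be $(\A^n,\O)$ or $(\F,\L)$. By a {\it linear form} we mean a polynomial of degree $\leq1$ in the first case, and a section of $\L$ in the second.

\begin{lemm}\label{esc}
Let $K$ be large, let $Y$ be a domain over $\Sigma$ with relatively compact image, and let $(y_j)$ be an escaping sequence. Put $a_j=\pi(y_j)$ and $a=\lim a_j\in\Sigma(K')$. Assume that, for some $N\geq1$:

{\rm (1)} there are uniformly bounded sections $F_j$ of $\L^N$ on $Y$, with $\|F_j(y_j)\|=1$, that vanish at the other points of $\pi^{-1}(a_j)$;

{\rm (2)} every bounded section of $\L^N$ on $Y_{K'}$ that vanishes on $\pi^{-1}(a)$ is a finite sum $\sum\sigma_iG_i$, where the $\sigma_i$ are linear forms vanishing at $a$.

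\noindent Then there is no compact set $Q$ and constant $A$ such that $\|F(y_j)\|\leq A\|F\|_Q$ for all $j$ and all $F\in H^0(Y,\L^N)$.
\end{lemm}
\begin{proof}
Let $F=\lim F_j$. We first show that $F$ vanishes at every $y\in\pi^{-1}(a)$. The image of $y$ in $Y$ has an affinoid neighbourhood $V$ that is finite \'etale over an affinoid neighbourhood $V_0$ of the image of $a$, on which $\L$ is trivial. For most $j$ we have $a_j\in V_0$ and $y_j\notin V$. Hence ${\rm Tr}_{V/V_0}(gF_j)(a_j)=0$ for all $g\in\O(V)$. In the limit, ${\rm Tr}_{V/V_0}(gF)(a)=0$ for all $g$, and so $F(y)=0$.

Write $F=\sum\sigma_iG_i$ as in (2), and suppose that $Q$ and $A$ exist. We may take $Q$ to be a finite union of affinoids. Approximate $G_i$ on $Q$ by an element of $H^0(Y,\L^{N-1})\otimes K'$, and represent the latter by a sequence $G_{i,j}$ of sections on $Y$. Represent $\sigma_i$ by linear forms $\sigma_{i,j}$ vanishing at $a_j$. If the approximation is close enough then, for most $j$,
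$$\Big\|F_j-\sum\nolimits_i\sigma_{i,j}G_{i,j}\Big\|_Q<1/A.$$
But this section has norm $1$ at $y_j$, a contradiction.
\end{proof}

\begin{coro}\label{cousin}
A Cousin domain is Stein.
\end{coro}
\begin{proof}
Being a Cousin domain is stable under extension of scalars. So $Y$ is holomorphically separable, by Proposition~\ref{fib}. Let $(y_j)$ be an escaping sequence. Proposition~\ref{fib} over $K'$ gives condition (2) of Lemma~\ref{esc}. To get (1), apply the same proposition, at the point $0$, to the disjoint union of copies of $Y$ indexed by $j$ and mapped to $\A^n$ by $\pi-a_j$; this is again a Cousin domain. Hence no hull contains an escaping sequence, and we conclude by (S1).
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We saw (a)$\Rightarrow$(b) in Remark~\ref{rem1}. The implication (b)$\Rightarrow$(a) follows from Propositions~\ref{der} and~\ref{acy}, and (a)$\Rightarrow$(c) is trivial. We prove (c)$\Rightarrow$(a) over any $K$, which we may assume to be large.

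First we reduce, as in \cite{DG}, to the case where $S$ is itself a domain over an affine space. Embed $S$ in $\A^m$, and choose a complement $E\subset S\times\A^m$ to the tangent bundle. The map $E\to\A^m$, $(s,v)\mapsto s+v$, is \'etale along the zero section. The canonical bundle of $E$ is trivial, so the \'etale locus $S'$ is the nonvanishing locus of a function; hence it is Stein. The domain $X\times_SS'$ is locally Stein over $S'$ and contains $X$ as a closed subspace. So we may replace $S$ by $S'$.

Let $f$ be a closed immersion of $S$ into an affine space. A {\it cell} is a compact subset $V\subset S$ defined by $|f|\leq r$ and finitely many conditions $|w|\leq\gamma$ or $|w|\geq\gamma$, with $w\in\O(S)$ and $\gamma>0$. Let $V^\eta$ be the open set obtained by relaxing these to strict inequalities, with a margin $\eta>0$. The $V^\eta$ form a basis of neighbourhoods of $V$. Call $V$ {\it good} if $\pi^{-1}(V^\eta)$ is Stein for small $\eta$. By (S3), a cell contained in an open set with Stein inverse image is good.

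We claim that {\it $V$ is good if $V\cap\{|w|\leq\gamma\}$ and $V\cap\{|w|\geq\gamma\}$ are}. Indeed, for small $\eta<\gamma$, the space $Z=\pi^{-1}(V^\eta)$ is the union of the Stein spaces $Z^-=\{|w|<\gamma+\eta\}$ and $Z^+=\{|w|>\gamma-\eta\}$. The set $V^\eta$ is relatively compact in $S$. So, for small $\eps$, the function $w$ varies by less than $\gamma-\eta$ on the $B_\eps$-orbits of its points. Hence $Z_\eps\cap Z^\pm=(Z^\pm)_\eps$, which is Stein by Lemma~\ref{thick}\,(ii). Thus $Z_\eps$ is a Cousin domain. It is Stein by Corollary~\ref{cousin}, and $Z$ is Stein by Lemma~\ref{thick}\,(iii).

The functions $|w|$ define the topology of $S$. By compactness, finitely many pairs $(w,\gamma)$ cut $\{|f|\leq r\}$ into cells, each contained in an open set with Stein inverse image. By the claim and induction, $\{|f|\leq r\}$ is good. Hence $\pi^{-1}\{|f|<r\}$ is Stein for every $r$, and $X$ is Stein by (S4).\qed

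\subsection{Proof of Theorem \ref{flag}}
To pass from sections of $\L^N$ to functions, we use the key lemma of Beilinson and Bernstein \cite{BB} in the following form.

\begin{lemm}\label{BB}
Let $V=H^0(\F,\L^N)$. The evaluation map $V\otimes\O\to\L^N$ has a right inverse which is a differential operator.
\end{lemm}
\begin{proof}
Consider the homogeneous bundle attached to an irreducible $P$-module of lowest weight $\mu$. The Casimir operator acts on its local sections by $|\mu-\rho|^2-|\rho|^2$, where $\rho$ is half the sum of the positive roots. The bundle $V\otimes\O$ is filtered by such bundles, with $\mu$ a weight of $V$. The quotient $\L^N$ corresponds to the lowest weight of $V$, which is the only one maximizing $|\mu-\rho|$. So a polynomial in the Casimir operator of $V\otimes\O$ kills the kernel of the evaluation map and induces the identity on $\L^N$.
\end{proof}

A Stein domain is locally Stein and contains no complete curve. Conversely, let $X$ be locally Stein over $\F$. Cover $\F$ by finitely many open sets $W$ with Stein inverse image, each relatively compact in a big cell and defined there by conditions $|w|<\gamma$ or $|w|>\gamma$, with $\gamma>0$. If $\eps\in|C^\times|$ is small, they are all $B_\eps$-stable. By Lemma~\ref{thick}\,(ii), $Y=X_\eps$ is then a locally Stein domain. By Theorem~\ref{main}, it is Stein over each big cell, and this remains true after any extension of scalars.

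\smallskip
{\it $Y$ is holomorphically convex}. ---
If not then, over a large field $K$, a hull $\widehat Q$ contains an escaping sequence $(y_j)$. The group $G(\O_K)$ acts transitively on $\F(K)$, normalizes $B_\eps$, and changes the metric by a bounded factor. Choose $g_j\in G(\O_K)$ sending $\pi(y_j)$ to the base point. Corollary~\ref{fib2}, applied to the disjoint union of the domains $(Y,g_j\pi)$, gives condition (1) of Lemma~\ref{esc} for $N\gg0$. Applied to $Y_{K'}$, it gives condition (2) for $N\gg0$.

Fix such an $N$. By Lemma~\ref{BB}, every $F\in H^0(Y,\L^N)$ can be written $F=\sum v_kD_k(F)$, where $(v_k)$ is a basis of $V$ and the $D_k:\L^N\to\O$ are differential operators. If $Q'$ is a compact neighbourhood of $Q$, we get
$$\|F(y_j)\|\leq\max_k\|v_k\|\,|D_kF|_Q\leq A\|F\|_{Q'},$$
with $A$ independent of $F$ and $j$. This contradicts Lemma~\ref{esc}.

\smallskip
{\it If $X$ contains no complete curve, it is Stein}. ---
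Let $Q\subset Y$ be compact, and let $U$ be a relatively compact open neighbourhood of $\widehat Q$. There is a map $f:Y\to\A^k$ with $|f|<1$ on $Q$ and $|f|>1$ on the topological boundary of $U$. It induces a proper map from $U'=U\cap\{|f|<1\}$ to the open unit polydisc. Its fibres over $C$-points are proper and quasi-finite over $\F$, hence projective. They contain no curve, so they are finite. Thus the map is finite and $U'$ is Stein.

The set $U'$ is open and closed in $\{|f|<1\}$. So, letting $Q$ grow, we obtain an exhaustion of $Y$ to which (S4) applies. Hence $Y=X_\eps$ is Stein, and so is $X$, by Lemma~\ref{thick}\,(iii).

\smallskip
{\it The case of a maximal parabolic}. ---
Assume that $X$ is connected and contains an irreducible complete curve $\Gamma$. For small $\eps$, it lies in a connected component $Y^\circ$ of $Y$. Let $y\in\Gamma(C)$ be a smooth point, and set
$$\mathfrak h=\{\xi\in{\rm Lie}\,G,\ (\xi f)(y)=0\text{ for all }f\in\O(Y^\circ)\}.$$
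This is a Lie subalgebra, since $\O(Y^\circ)$ is stable under ${\rm Lie}\,G$. It contains the parabolic subalgebra attached to $\pi(y)$, and the inclusion is strict because functions are constant on $\Gamma$. So $\mathfrak h={\rm Lie}\,G$. All derivatives of all functions then vanish at $y$, i.e., $\O(Y^\circ)=C$.

Being holomorphically convex, $Y^\circ$ is therefore compact. Hence $X=Y^\circ$ is finite \'etale over $\F$. Such a cover is algebraic, and thus trivial.\qed

\subsection{Proof of Corollary \ref{cov}}
Cover the base by countably many affinoids over which the covering is a disjoint union of connected finite \'etale pieces. Each piece is compact, so it meets only countably many others. A connected covering is therefore countable at infinity, i.e., it is a domain. It is locally Stein by (S3). Now (i) follows from Theorem~\ref{main}, and (ii) from Theorem~\ref{flag}.\qed

\end{document}
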